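# Rectifiability from metric differentiability: a proof by folding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caamaño, Durand-Cartagena, Jaramillo, Prieto and Soultanis proved that metric differentiability and bi-Lipschitz embeddability together imply rectifiability. Their proof rests on the solution of Cheeger's conjecture, and hence on Alberti representations and the De Philippis–Rindler theorem. We give a short proof that uses only basic measure theory and finite-dimensional convexity. A compact Lebesgue null set can be folded over by a piecewise isometry arbitrarily close to the identity, and an infinite composition of such folds violates differentiability. The argument also proves Cheeger's conjecture and the converse of Rademacher's theorem.

## 1. Introduction

### The theorem

Let $(X,d)$ be a complete separable metric space with a Borel regular measure $\mu$ that is finite on bounded sets. An $n$-dimensional *chart* $(U,\varphi)$ consists of a Borel set $U\subset X$ with $\mu(U)>0$ and a Lipschitz map $\varphi:X\to\mathbb R^n$.

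A map $f$ from $U$ to a metric space $Y$ *admits a metric differential* if, for $\mu$-a.e. $x\in U$, there is a seminorm $\operatorname{md}_xf$ on $\mathbb R^n$ such that
$$d_Y(f(y),f(x))=\operatorname{md}_xf\big(\varphi(y)-\varphi(x)\big)+o(d(x,y))\qquad\text{as }U\ni y\to x.$$
The definition in [CDJPS] also requires Borel dependence on $x$, which we will not need. We write $\operatorname{Lip}f(x)=\limsup_{y\to x}|f(y)-f(x)|/d(x,y)$, with value $0$ at isolated points.

**Theorem 1** ([CDJPS, Theorem 1.2]). *Let $(U,\varphi)$ be an $n$-dimensional chart and $\mathcal C$ a collection of metric spaces. Assume that:*

- *(a) for $\mu$-a.e. $x\in U$, we have $\operatorname{Lip}(a\cdot\varphi|_U)(x)>0$ for all $a\in S^{n-1}$;*
- *(b) some member of $\mathcal C$ contains an isometric copy of a nondegenerate interval;*
- *(c) every Lipschitz map from $U$ to a member of $\mathcal C$ admits a metric differential;*
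- *(d) $U$ has a bi-Lipschitz embedding into some member of $\mathcal C$.*

*Then $(U,d,\mu|_U)$ is $n$-rectifiable. More precisely, $\mu|_U\ll\mathcal H^n$, and there are countably many disjoint compact sets $U_i\subset U$ with $\mu(U\setminus\bigcup_iU_i)=0$ such that each $\varphi|_{U_i}$ is bi-Lipschitz and the measures $\mu$ and $\mathcal H^n$ are mutually absolutely continuous on $\bigcup_iU_i$.*

This wording makes explicit two conventions about null sets. Both are necessary.

- The exceptional set in (a) does not depend on $a$, and this is how the hypothesis is used in [CDJPS, §3]. Otherwise the unit circle would be a counterexample, with arc length, $\varphi$ the inclusion into $\mathbb R^2$, and $\mathcal C=\{\mathbb R^2\}$.
- The conclusion is written in [CDJPS] as $\mu|_U\simeq\mathcal H^n|_U$. In general the direction $\mathcal H^n\ll\mu$ holds only after a $\mu$-null set is removed from $U$. For example, take $X=U=\mathbb R$, $\varphi=\mathrm{id}$, $\mathcal C=\{\mathbb R\}$, and let $\mu$ be Lebesgue measure restricted to $[0,1]$.

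### Previous work

Theorem 1 develops a principle of Cheeger [Ch, §14] and generalises a result of Kell and Mondino [KM, Theorem 3.7]. A related recent result for targets with the Radon–Nikodym property is in [CES].

The difficult assertion is $\mu|_U\ll\mathcal H^n$. For $X=U=\mathbb R^n$, $\varphi=\mathrm{id}$ and $\mathcal C=\{\mathbb R^n\}$, it already contains the converse of Rademacher's theorem, which De Philippis and Rindler [DR] proved building on Alberti and Marchese [AM].

The proof in [CDJPS] upgrades metric differentials to linear ones and then quotes the solution of Cheeger's conjecture by De Philippis, Marchese and Rindler [DMR]. That solution has three ingredients:

1. Bate's construction of independent Alberti representations [Ba];
2. their conversion into normal currents [AM];
3. the structure theorem for $\mathcal A$-free measures [DR], proved by blow-up and Fourier multiplier estimates.

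There is a later proof of Cheeger's conjecture for PI spaces [EM], which also relies on [DR]. There is also an alternative proof of the third ingredient through $\mathcal A$-quasiconvexity [Q, §4]. I know of no earlier proof of Theorem 1 that avoids this machinery.

### What is new

We prove Theorem 1 without any of these results and without constructing linear differentials. Lemma 2 constructs one fold. Proposition 3 composes infinitely many folds and gives absolute continuity. This use of folds is, to my knowledge, new. Compositions of $1$-Lipschitz maps are $1$-Lipschitz, and products of orthogonal matrices are orthogonal, so the iteration needs no cut-off functions or smoothing.

We use only these textbook facts:

- inner regularity of $\mu$, and the theorems of Fubini and Radon–Nikodym;
- the elementary properties of Hausdorff measure;
- separation of a point from a compact convex set;
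- the boundary of a convex set is Lebesgue null.

Several ideas come from elsewhere. In his solution of Laczkovich's problem, Gáspár [G] proved that null sets can be covered by thin "generalized strips", defined through proximal maps of polyhedral convex functions. Steps 1 and 2 of Lemma 2 reprove the compact case of that covering result. As in [G], we fix finitely many slopes and adjust the heights, but a maximisation and a count replace Brouwer's theorem and the limiting argument used there. Adjusting one height at a time is familiar from the auction algorithm [Be].

The decomposition and the map in Step 3 of Lemma 2 are the classical constructions of Minty [Mi] and Moreau [Mo]. Perturbing at rapidly decreasing scales is the usual way to destroy differentiability; see [AM, Ba]. The use of the geodesic, the trick of adding chart coordinates to recover a sign, and the idea of the bi-Lipschitz decomposition come from [CDJPS]. All these steps are proved below.

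## 2. Folding a null set

For $E\subset\mathbb R^n$, let $|E|$ be its Lebesgue measure and $E_r$ its closed $r$-neighbourhood. Balls are open.

Call an affine map of $\mathbb R^n$ a *flip* if its linear part is $Q=I-2\pi$, where $\pi$ is a nonzero orthogonal projection. Then $Q$ is orthogonal and $\|Q-I\|=2$ in operator norm.

**Lemma 2.** *Let $E\subset\mathbb R^n$ be compact with $|E|=0$, let $\nu$ be a finite Borel measure on $E$, and let $\varepsilon>0$. There is a $1$-Lipschitz map $R:\mathbb R^n\to\mathbb R^n$ with $\|R-\mathrm{id}\|_\infty\le\varepsilon$ such that $\nu$-almost every point has a neighbourhood in $\mathbb R^n$ on which $R$ agrees with a flip.*

The model, for $E=\{0\}\subset\mathbb R$, is a pleat: $R$ has slope $-1$ on a short interval around $0$ and slope $1$ elsewhere. In general we cut $\mathbb R^n$ into convex cells and pull them slightly apart, so that the gaps cover $E$. The map $R$ translates the cells and flips the gaps.

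*Proof.* **Step 1: the cells.** Choose $\delta>0$ with $|E_{2\delta}|<|B(0,\varepsilon/4)|$. Let $P$ be a maximal subset of $B(0,\varepsilon/2)$ whose points are at mutual distance at least $\delta$. The balls $B(p,\delta)$, $p\in P$, cover $B(0,\varepsilon/2)$, so $\#P\cdot\delta^n\ge(\varepsilon/2)^n$.

For $b\in\mathbb R^P$, put $\ell_p(y)=p\cdot y-b_p$ and define the possibly empty cells
$$C_p=C_p(b)=\{y\in\mathbb R^n:\ \ell_p(y)\ge\ell_q(y)\text{ for all }q\in P\}.$$
Adding two of the defining inequalities gives
$$(y-y')\cdot(p-q)\ge0\qquad\text{for }y\in C_p,\ y'\in C_q. \tag{1}$$
Hence $|(y+p)-(y'+q)|\ge|p-q|$, so the translated cells $C_p+p$ are at mutual distance at least $\delta$.

Consequently, *for every $b$, some translated cell misses $E_\delta$*. Otherwise $E_{2\delta}$ would contain $\#P$ disjoint balls of radius $\delta/2$, whose total volume is at least $|B(0,\varepsilon/4)|$.

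**Step 2: the choice of $b$.** Let
$$\mathcal B=\{b\in[0,\infty)^P:\ C_p(b)+p\text{ meets }E_\delta\text{ whenever }b_p>0\}.$$
This set contains $0$, and it is closed because $E_\delta$ is compact.

It is also bounded. Given $b\in\mathcal B$, Step 1 provides $q$ with $b_q=0$. If $b_p>0$, choose $z\in E_\delta$ with $z-p\in C_p$. Then $\ell_p(z-p)\ge\ell_q(z-p)$ says that $b_p\le(p-q)\cdot(z-p)$, and the right side is bounded independently of $b$.

Fix $b\in\mathcal B$ maximising $\sum_pb_p$, and write $S(y)=\{p\in P:y\in C_p\}$. We claim that
$$S(y)=\{p\}\quad\Longrightarrow\quad y+p\notin E_\delta. \tag{2}$$
Suppose instead that $S(y)=\{p\}$ and $y+p\in E_\delta$. Increase $b_p$ slightly. The point $y$ remains in $C_p$, because $\ell_p(y)>\ell_q(y)$ for all $q\neq p$. The other cells can only grow. So the new vector still lies in $\mathcal B$, contradicting maximality.

**Step 3: the map.** Every $z\in\mathbb R^n$ can be written as
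$$z=y+u,\qquad u\in\operatorname{conv}S(y). \tag{3}$$
Indeed, let $y$ minimise the continuous coercive function $y\mapsto\max_p\ell_p(y)+\frac12|z-y|^2$. If $z-y\notin\operatorname{conv}S(y)$, there is a vector $e$ with
$$\max_{p\in S(y)}p\cdot e-(z-y)\cdot e<0.$$
The left side is the one-sided derivative of that function at $y$ in the direction $e$, which contradicts minimality.

Define $R(z)=y-u$. If $z'=y'+u'$ is another decomposition of the form (3), averaging (1) gives $(y-y')\cdot(u-u')\ge0$. Therefore
$$|z-z'|^2-|(y-u)-(y'-u')|^2=4(y-y')\cdot(u-u')\ge0.$$
Thus $R$ is well defined and $1$-Lipschitz. Also $|R(z)-z|=2|u|\le\varepsilon$.

For nonempty $S\subset P$, let
$$W_S=\{y:S(y)=S\}+\operatorname{conv}S.$$
These finitely many sets are convex, and they cover $\mathbb R^n$ by (3). Let $\pi_S$ be the orthogonal projection onto the span of $\{p-q:p,q\in S\}$.

Take $z=y+u$ and $z'=y'+u'$ in $W_S$, with $S(y)=S(y')=S$ and $u,u'\in\operatorname{conv}S$. Applying (1) to the pairs $(p,q)$ and $(q,p)$ in $S$ shows that $\pi_S(y-y')=0$. Since $u-u'$ lies in the range of $\pi_S$, we get $u-u'=\pi_S(z-z')$. Hence
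$$R(z)-R(z')=(I-2\pi_S)(z-z').$$
If $W_S$ meets $E_\delta$, then $\#S\ge2$ by (2), so $\pi_S\ne0$. Therefore $R$ agrees with a flip near every point of $E_\delta\setminus N$, where $N=\bigcup_S\partial W_S$ is a closed Lebesgue null set.

**Step 4: avoiding the creases.** By Fubini's theorem,
$$\int\nu(N+t)\,dt=\int|z-N|\,d\nu(z)=0.$$
Choose $t\in B(0,\delta)$ with $\nu(N+t)=0$. For $\nu$-a.e. $z$ we then have $z-t\in E_\delta\setminus N$. The map $z\mapsto R(z-t)+t$ has all the required properties. ∎

## 3. Composing the folds

Let $(M,d)$ be a metric space and $\varphi:M\to\mathbb R^n$ a Lipschitz map. For a real- or vector-valued function $f$ on $M$ and $y\neq x$, write
$$\Delta f(x,y)=\frac{f(y)-f(x)}{d(x,y)}.$$
Let $L(x)$ be the set of all limits of $\Delta\varphi(x,y_k)$ along sequences $y_k\to x$ in $M\setminus\{x\}$.

**Proposition 3.** *Let $\mu$ be a nonzero finite Borel measure on a compact set $K\subset M$. Assume that:*

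- *(S) $L(x)$ spans $\mathbb R^n$ for $\mu$-a.e. $x\in K$;*
- *(D) for each Lipschitz $f:M\to\mathbb R$, the following holds at $\mu$-a.e. $x\in K$: whenever $y_k\to x$ in $M\setminus\{x\}$ and $\Delta\varphi(x,y_k)$ converges, so does $|\Delta f(x,y_k)|$.*

*Then $|\varphi(K)|>0$.*

*Proof.* After multiplying $\varphi$ and $\mu$ by constants, we may assume that $\varphi$ is $1$-Lipschitz and $\mu(K)=1$. Suppose that $E=\varphi(K)$ is Lebesgue null, and let $\nu=\varphi_\#\mu$.

**Step 1: folds and scales.** Start with $\varepsilon_1=1$. Given $\varepsilon_k$, let $R_k$ be the map from Lemma 2 for $E$, $\nu$ and $\varepsilon_k$. We will choose $0<s_k<r_k<\varepsilon_k$ so that each of the following statements holds for all $x\in K$ outside a Borel set of measure at most $4^{-k}$.

- (i) $R_k$ agrees with a flip on $B(\varphi(x),r_k)$.
- (ii) For every $v\in L(x)$ there is $y\in M$ with $s_k<d(x,y)<r_k$ and $|\Delta\varphi(x,y)-v|<2r_k$.

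For (i), the points near which $R_k$ agrees with a flip form an open set of full $\nu$-measure. On any ball inside this set, $R_k$ is a single flip, by connectedness. So every sufficiently small $r_k$ works. Fix one.

For (ii), cover the closed unit ball of $\mathbb R^n$ by finitely many balls $B(w,r_k)$. For each centre $w$ and each $s\ge0$, put
$$O_w(s)=\{x\in K:\ \text{some }y\in M\text{ has }s<d(x,y)<r_k\text{ and }\Delta\varphi(x,y)\in B(w,r_k)\}.$$
These sets are open in $K$, and they increase to $O_w(0)$ as $s\downarrow0$. Choose $s_k\in(0,r_k)$ so that $\bigcup_w\big(O_w(0)\setminus O_w(s_k)\big)$ has measure at most $4^{-k}$. Let $x$ lie outside this union and let $v\in L(x)$. Since $|v|\le1$, some $B(w,r_k)$ contains $v$. Then $x\in O_w(0)$ by the definition of $L(x)$, so $x\in O_w(s_k)$. This gives (ii).

Set $\varepsilon_{k+1}=2^{-k}s_k$ and continue. Since $2\sum_{k\ge1}4^{-k}<1$, there is a Borel set $K'\subset K$ of positive measure on which (i) and (ii) hold for every $k$.

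**Step 2: the limit map.** The maps
$$H_k=R_1\circ R_2\circ\dots\circ R_k$$
are $1$-Lipschitz, and so
$$\|H_{k+1}-H_k\|_\infty=\|H_k\circ R_{k+1}-H_k\|_\infty\le\varepsilon_{k+1}.$$
Since $\varepsilon_{k+1}\le\varepsilon_k/2$, they converge uniformly to a $1$-Lipschitz map $H$, with
$$\|H-H_k\|_\infty\le2\varepsilon_{k+1}=2^{1-k}s_k. \tag{4}$$
Put $h=H\circ\varphi:M\to\mathbb R^n$. Fix $x\in K'$ such that $L(x)$ spans $\mathbb R^n$ and the property in (D) holds at $x$ for the finitely many functions $h_i$ and $h_i+\varphi_j$, $1\le i,j\le n$.

By (i), $R_k$ is a flip on $B_k=B(\varphi(x),r_k)$. Let $Q_k$ be its linear part there. We have $R_{k+1}(B_{k+1})\subset B_k$, because
$$r_{k+1}+\varepsilon_{k+1}<2\varepsilon_{k+1}\le s_k<r_k.$$
By induction, $H_k$ is affine on $B_k$, with orthogonal linear part $A_k=Q_1\cdots Q_k$. In particular,
$$\|A_{k+1}-A_k\|=\|A_k(Q_{k+1}-I)\|=2\qquad\text{for all }k. \tag{5}$$

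**Step 3: the contradiction.** Let $v\in L(x)\setminus\{0\}$, and let $y_k$ be the point given by (ii) at stage $k$. Then $y_k\to x$ and $\Delta\varphi(x,y_k)\to v$. Since $\varphi(y_k)\in B_k$ and $d(x,y_k)>s_k$, estimate (4) gives
$$|\Delta h(x,y_k)-A_k\Delta\varphi(x,y_k)|\le\frac{2\|H-H_k\|_\infty}{s_k}\le2^{2-k}.$$
Thus $\Delta h(x,y_k)=A_kv+o(1)$.

Choose $j$ with $v_j\neq0$. Fix $i$, and let $t_k$ be the $i$-th coordinate of $A_kv$. Property (D) for $h_i$ and $h_i+\varphi_j$ shows that $|t_k|$ and $|t_k+v_j|$ converge. Hence so does
$$t_k=\frac{|t_k+v_j|^2-|t_k|^2-v_j^2}{2v_j}.$$
So $A_kv$ converges for every $v\in L(x)$. Since $L(x)$ spans $\mathbb R^n$, the matrices $A_k$ converge. This contradicts (5). ∎

## 4. Proof of Theorem 1

**Absolute continuity.** Take $M=U$. We check that the properties in (S) and (D) hold at almost every point of $U$.

Since $\Delta\varphi$ is bounded, any unit vector $a$ orthogonal to $L(x)$ satisfies $\operatorname{Lip}(a\cdot\varphi|_U)(x)=0$. So (a) gives (S).

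For (D), use (b) to choose an isometric embedding $\gamma:[-c,c]\to Y\in\mathcal C$ with $c>0$. Let $\tau:\mathbb R\to[-c,c]$ be the nearest-point map. Given a Lipschitz $f:U\to\mathbb R$, put $f_m=\gamma\circ\tau\circ(f/m)$ for $m=1,2,\dots$. By (c), at almost every $x\in U$ all the $f_m$ have metric differentials. At such a point, choose $m$ with $|f(x)|<mc$. For $y$ near $x$ we have $|f(y)-f(x)|=m\,d_Y(f_m(y),f_m(x))$, and therefore
$$|\Delta f(x,y)|=m\operatorname{md}_xf_m\big(\Delta\varphi(x,y)\big)+o(1).$$
Seminorms on $\mathbb R^n$ are continuous, so (D) follows.

Now let $A\subset U$ be Borel with $\mu(A)>0$. It contains a compact set $K$ with $0<\mu(K)<\infty$. Proposition 3, applied to $\mu|_K$, gives $|\varphi(K)|>0$. As $\varphi$ is Lipschitz, $\mathcal H^n(A)\ge\mathcal H^n(K)>0$. This proves $\mu|_U\ll\mathcal H^n$.

**Bi-Lipschitz pieces.** By (d), there are a Lipschitz map $\iota:U\to Z\in\mathcal C$ and $\lambda>0$ with $d_Z(\iota(x),\iota(y))\ge\lambda\,d(x,y)$. By (c), for almost every $x\in U$ there is $C_x<\infty$ such that
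$$\lambda\,d(x,y)\le C_x|\varphi(y)-\varphi(x)|+o(d(x,y))\qquad\text{as }U\ni y\to x.$$
So almost every $x\in U$ belongs to one of the sets
$$T_m=\{x\in U:\ d(x,y)\le m|\varphi(y)-\varphi(x)|\text{ for all }y\in U\text{ with }d(x,y)<1/m\}.$$
Each $T_m$ is closed in $U$, and $\varphi$ is bi-Lipschitz on every subset of $T_m$ of diameter less than $1/m$. By separability, almost all of $U$ is a countable disjoint union of bounded Borel sets $G$ on which $\varphi$ is bi-Lipschitz.

**Equivalence of the measures.** Each such $G$ is bi-Lipschitz equivalent to a bounded subset of $\mathbb R^n$, so $\mathcal H^n(G)<\infty$. By the Radon–Nikodym theorem, $\mu|_G=\theta\,\mathcal H^n|_G$ for a Borel function $\theta\ge0$. The set $G\cap\{\theta=0\}$ is $\mu$-null, and on $G\cap\{\theta>0\}$ the measures $\mu$ and $\mathcal H^n$ have the same null sets.

By inner regularity, each $G\cap\{\theta>0\}$ contains countably many disjoint compact sets that cover it up to a $\mu$-null set. These compact sets, taken over all $G$, are the required $U_i$. The maps $(\varphi|_{U_i})^{-1}$ are Lipschitz, have compact domains in $\mathbb R^n$, and their images cover almost all of $U$. Hence $(U,d,\mu|_U)$ is $n$-rectifiable. ∎

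## 5. Two known theorems as by-products

**Cheeger's conjecture** [DMR]. Let $(U,\varphi)$ be a Cheeger chart. This means that for each Lipschitz $f:X\to\mathbb R$ and almost every $x\in U$, there is a unique linear map $\mathrm d_xf$ with
$$\Delta f(x,y)=\mathrm d_xf(\Delta\varphi(x,y))+o(1)\qquad\text{as }X\ni y\to x.$$
Take $M=X$. Existence of differentials gives (D), and uniqueness for $f=0$ gives (S). By Proposition 3, every compact $K\subset U$ with $|\varphi(K)|=0$ is $\mu$-null. By inner regularity, $\varphi_\#(\mu|_U)$ is absolutely continuous with respect to Lebesgue measure.

**The converse of Rademacher's theorem** [DR]. Take $X=U=\mathbb R^n$ and $\varphi=\mathrm{id}$ above. If every Lipschitz function on $\mathbb R^n$ is differentiable almost everywhere with respect to a Radon measure $\mu$, then $\mu$ is absolutely continuous with respect to Lebesgue measure.

## References

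[AM] G. Alberti and A. Marchese, *On the differentiability of Lipschitz functions with respect to measures in the Euclidean space*, Geom. Funct. Anal. 26 (2016), 1–66.

[Ba] D. Bate, *Structure of measures in Lipschitz differentiability spaces*, J. Amer. Math. Soc. 28 (2015), 421–482.

[Be] D. P. Bertsekas, *The auction algorithm: a distributed relaxation method for the assignment problem*, Ann. Oper. Res. 14 (1988), 105–123.

[CDJPS] I. Caamaño, E. Durand-Cartagena, J. Á. Jaramillo, Á. Prieto and E. Soultanis, *Connections between metric differentiability and rectifiability*, arXiv:2403.18440.

[CES] I. Caamaño, S. Eriksson-Bique and E. Soultanis, *Embeddability and rectifiability of Lipschitz differentiability spaces*, arXiv:2609.06700.

[Ch] J. Cheeger, *Differentiability of Lipschitz functions on metric measure spaces*, Geom. Funct. Anal. 9 (1999), 428–517.

[DMR] G. De Philippis, A. Marchese and F. Rindler, *On a conjecture of Cheeger*, in Measure Theory in Non-Smooth Spaces, De Gruyter, 2017; arXiv:1607.02554.

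[DR] G. De Philippis and F. Rindler, *On the structure of $\mathcal A$-free measures and applications*, Ann. of Math. 184 (2016), 1017–1039.

[EM] S. Eriksson-Bique and M. Murugan, *On the energy image density conjecture of Bouleau and Hirsch*, arXiv:2510.13659.

[G] A. Gáspár, *Solution of Laczkovich's Lipschitz mapping problem*, arXiv:2610.38834.

[KM] M. Kell and A. Mondino, *On the volume measure of non-smooth spaces with Ricci curvature bounded below*, arXiv:1607.02036.

[Mi] G. J. Minty, *Monotone (nonlinear) operators in Hilbert space*, Duke Math. J. 29 (1962), 341–346.

[Mo] J.-J. Moreau, *Proximité et dualité dans un espace hilbertien*, Bull. Soc. Math. France 93 (1965), 273–299.

[Q] *Quantified rigidity of $\mathcal A$-free Young measure concentrations*, preprint, arXiv:2606.16762.
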